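\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Finiteness of Meromorphic Hitchin Systems in Each Dimension}
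\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider all meromorphic Hitchin systems of a given dimension, for all reductive groups, all curves, and poles of any order. We prove that their bases and discriminants form finitely many algebraic families, and that their fibrations by smooth tori have finitely many diffeomorphism types. If the degree of the polarisation is bounded, or if the monodromy is absolutely irreducible, the associated Jacobian systems also form finitely many algebraic families. These results hold for every algebraic integrable system whose Hamiltonians grow polynomially in the special K\"ahler distance. No $\C^*$-action is assumed. The main step is to show that the poles of the periods define a canonical compactification of the base, which is of Fano type and has volume at most one.
\end{abstract}

\keywords{nonabelian Hodge spaces; meromorphic Hitchin systems; special K\"ahler geometry; boundedness; Painlev\'e equations}

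\maketitle

\section{Introduction}

\subsection{General motivation: is the classification finite?}

A wild nonabelian Hodge space is a hyperk\"ahler manifold attached to a reductive group, a compact Riemann surface and some singularity data \cite{BB,Boa}. In one complex structure it is a moduli space of irregular connections, and so the phase space of an isomonodromy system. In another it is a moduli space of meromorphic Higgs bundles, which the Hitchin map makes into an algebraic integrable system. Boalch \cite{Boa} proposed to classify these spaces, regarding each choice of group, curve and singularities as one representation of an abstract space. In complex dimension two his list has eleven families, eight of which belong to the Painlev\'e equations.

The first question about such a classification is whether it is finite in each dimension. The defining data do not answer it, because the dimension bounds neither the rank of the group nor the number and orders of the poles. For $\GL_r$ on $\PP^1$, many representations of one space are related by Fourier transforms, twists and M\"obius transformations. Dou\c{c}ot \cite{Dou} describes, for arbitrary singularities, those lying in one orbit of the group $\mathrm{SL}_2(\C)$ containing the Fourier transform. He also points out that one space may have representations with different structure groups. No comparable set of operations is known for a general reductive group.

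In this article we prove a finiteness theorem for the integrable systems, for all groups and singularities at once. The proof does not reduce one representation to another. It uses a single property of Hitchin systems, a growth estimate.

\subsection{Earlier finiteness results}

For $\GL_r$ on $\PP^1$ with unramified singularities, Hiroe and Oshima \cite{HO} showed that there are finitely many fundamental spectral types for each index of rigidity. Rains \cite{Rai} treats these systems, including the ramified ones, through rational surfaces. The closest result for other groups is due to Alekseev \cite{Ale}. He considers classical groups, simple poles with nilpotent residues, and a fixed pointed curve. He proves that finitely many varieties then occur in each dimension, up to abelian covers in the case of $\mathrm{SL}_r$ in positive genus. In complex dimension two, Cao \cite{Cao1,Cao2} has recently realised the ALG and ALG$^*$ gravitational instantons as Hitchin spaces.

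The same question is asked in physics about Seiberg--Witten geometries. In the scale-invariant case, Caorsi and Cecotti \cite{CC1} observed that the base is a cone over a log Fano variety, and Cecotti \cite[Section~6.3]{Cec} identified the control of the discriminant as the missing step towards finiteness. Without scale invariance there is a further difficulty, noted in \cite{AM}: one conical geometry might have infinitely many inequivalent deformations. Hitchin systems with general residues or general irregular types are not scale invariant.

For compact Lagrangian fibrations, finiteness was proved by Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS}, after work of Sawon \cite{Saw}. There the base is projective from the start. Here it is affine, and most of the work goes into finding the right compactification.

\subsection{Main results}

All varieties are complex and irreducible unless they are moduli spaces or fixed loci. A \emph{symplectic variety} \cite{Bea} is a normal variety with an algebraic symplectic form on its smooth locus that extends to a regular form on a resolution. Smooth symplectic varieties are the main case of interest.

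\begin{Definition}
An \emph{integrable system} of dimension $2n>0$ is a symplectic variety $(X,\omega)$ of dimension $2n$ with a projective surjective morphism $h\colon X\to B$, with connected fibres, onto a normal affine variety. We require the general fibre to be a smooth Lagrangian subvariety of~$X^{\reg}$.
\end{Definition}

Let $U\subset B^{\reg}$ be the largest open subset over which $h$ is smooth. We call $h^{-1}(U)\to U$ the \emph{Liouville fibration}. It is a torsor under an abelian scheme $\cA\to U$, and $\omega$ gives an isomorphism $\iota\colon\Omega^1_U\to\Lie\cA$. We call $(B,\cA,\iota)$ the \emph{Jacobian system}. If $h$ has a rational section, then $X$ is birational to $\cA$. Through $\iota$, a polarisation of $\cA$ defines a metric on $U$, the special K\"ahler metric \cite{Fre}.

\begin{Definition}
The system has \emph{polynomial growth} if for every $u\in\cO(B)$ there are constants $C,k$ such that $|u(b)|\le C(1+\operatorname{dist}(b_0,b))^k$ for all $b\in U$. Here $b_0\in U$ is a base point and the distance is that of the special K\"ahler metric.
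\end{Definition}

A collection of objects is \emph{bounded} if each of them is isomorphic to a fibre of one algebraic family over a scheme of finite type.

\begin{Theorem}[Section~\ref{s:finite}]\label{t:main}
Fix $n$, and consider all integrable systems of dimension $2n$ and of polynomial growth.
\begin{enumerate}
\item We have $U=B^{\reg}\smallsetminus\Delta$ for a reduced divisor $\Delta\subset B$. There is a closed embedding $B\subset\C^r$ such that $r$, $\deg B$ and $\deg\Delta$ are bounded in terms of $n$.
\item The Liouville fibrations have finitely many types up to fibre-preserving diffeomorphism. In particular, finitely many monodromy groups in $\GL_{2n}(\Z)$ occur up to conjugacy.
\item For each $d$, the Jacobian systems admitting a polarisation of degree at most $d$ form a bounded collection.
\item The Jacobian systems for which every monodromy-invariant class in $H^2$ of a smooth fibre has type $(1,1)$ form a bounded collection. These include all systems with absolutely irreducible monodromy.
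\end{enumerate}
\end{Theorem}

By a \emph{meromorphic Hitchin system} we mean an integrable system that arises from a symplectic leaf in a moduli space of meromorphic $G$-Higgs bundles, possibly equivariant for a finite group (Definition~\ref{d:hitchin}). The finite group allows for parabolic structures and twisted irregular classes.

\begin{Theorem}[Proposition~\ref{p:hitchin}]\label{t:hitchin}
Every meromorphic Hitchin system has polynomial growth. Hence Theorem~\ref{t:main} applies to the collection of all meromorphic Hitchin systems of dimension $2n$, for all reductive groups, all compact Riemann surfaces and all polar parts.
\end{Theorem}

Some growth condition is necessary. If $p$ is a polynomial with $k$ simple roots, the elliptic surface $y^2=x^3+p(u)$ over $\C$, with $\omega=du\wedge dx/y$, is a smooth integrable system with $k$ singular fibres. Some condition is also necessary in (3) and (4), since the cotangent bundle of any abelian variety has polynomial growth.

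Theorem~\ref{t:main} rests on a structure theorem. We give each $u\in\cO(B)$ a \emph{degree}, its order of growth relative to the periods of $\omega$ (Definition~\ref{d:degree}). This depends only on $(X,\omega)$, and so not on a choice of representation. It replaces the grading of the scale-invariant case.

\begin{Theorem}[Section~\ref{s:compact}]\label{t:structure}
Let $X\to B$ be an integrable system of dimension $2n$ and of polynomial growth.
\begin{enumerate}
\item Every nonconstant function on $B$ has degree at least $1$.
\item The functions of degree at most $d$ form a space of dimension $(\vol(X)+o(1))\,d^n/n!$, where
\[0<\vol(X)\le 1.\]
\item There is an integer $m$, depending only on $n$, such that the functions of degree at most $m$ embed $B$ in an affine space. The projective closure $B^\sharp$ of the image has degree $m^n\vol(X)$ and is of Fano type.
\end{enumerate}
\end{Theorem}

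Fano type means that $(B^\sharp,\Xi)$ is klt and $-(K_{B^\sharp}+\Xi)$ is ample for some effective $\Q$-divisor $\Xi$. The inequalities in (1) and (2) are attained by the cotangent bundle of an abelian variety. They are analogues of the Lichnerowicz and Bishop bounds for Ricci-flat cones \cite{GMSY}.

Here is the outline of the proof. On a suitable compactification of a finite cover of $U$, the vector of periods has a polar divisor $L$. Polynomial growth makes $L$ big. Using limit mixed Hodge structures, we show that $L$ is nef. We then show that along every boundary divisor on which $L$ is big, the metric grows at the same rate in all directions, up to logarithmic factors. This is the key step (Proposition~\ref{p:key}). It makes the logarithmic cotangent sheaf at least as negative as $-L$, and a jet argument in the style of Ran and Clemens \cite{RC} bounds the volume of $L$. The base point free theorem then bounds the base and the discriminant. The last step, from the base to the monodromy by Zarhin's trick, follows the strategy of \cite{EFGMS}. The hypothesis in part (4) of Theorem~\ref{t:main} is their condition of ``Picard type''.

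\subsection{Outlook}

Our results concern the base, the discriminant and the smooth fibres. We do not bound the singular fibres, so we do not prove that the total spaces, or the corresponding wild character varieties, have finitely many diffeomorphism types. In this respect the conclusion of \cite{Ale} is stronger in the cases it covers. The constants we obtain are also far too large for an enumeration in dimension four or more.

\subsection{Contents}

Section~\ref{s:growth} reviews the special K\"ahler metric and proves Theorem~\ref{t:hitchin}. Section~\ref{s:polar} studies the polar divisor of the periods. Sections~\ref{s:compact} and~\ref{s:finite} prove Theorems~\ref{t:structure} and~\ref{t:main}. Section~\ref{s:painleve} works out the two-dimensional case, which contains the Painlev\'e spaces.

\section{Integrable systems of polynomial growth}\label{s:growth}

\subsection{The special K\"ahler metric}

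Let $h\colon X\to B$ be an integrable system. Then $\cO(X)=\cO(B)$. Since $X$ is normal, the Poisson bracket extends to $\cO_X$. So each $u\in\cO(B)$ has a Hamiltonian vector field $v_u$ on all of $X$. These fields commute, are tangent to the fibres, and are complete because $h$ is proper. Their flows give an action of $T^*U$ on $h^{-1}(U)$ that is transitive on the fibres. The stabilisers form a lattice $\Lambda\subset T^*U$, the local system of first homology groups of the fibres, and $\cA=T^*U/\Lambda$.

Let $\cV=R^1h_*\C\otimes\cO_U$, with its Gauss--Manin connection $\nabla$, and let $E\subset\cV$ be the Hodge bundle. Thus $\Lie\cA=E^*$ and $\iota(du)=v_u$. Contraction with $\omega$ gives an algebraic isomorphism
\[\Phi\colon T_U\longrightarrow E,\qquad \Phi^t(v_u)=du.\]
As a $\cV$-valued one-form, $\Phi$ is closed. Indeed, its pairing with a flat family of one-cycles is the integral of $\omega$ along those cycles.

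A polarisation $\eta$ gives a flat K\"ahler metric on each smooth fibre, and $\|du\|$ is by definition the length of $v_u$ in that metric. The dual norm on $T_U\cong E$ is a constant multiple of the Hodge norm. If $\eta'$ is a second polarisation, then $k\eta-\eta'$ and $k\eta'-\eta$ are polarisations for large $k$. So the two metrics are uniformly equivalent, and polynomial growth does not depend on $\eta$.

If $\alpha$ is any smooth closed real $(1,1)$-form of class $\eta$ on a smooth fibre $F$, then the average of its translates is the flat K\"ahler form. Since $v_u$ is translation invariant,
\begin{equation}\label{e:average}
\|du\|^2=\int_F|v_u|_\alpha^2\,d\mu,
\end{equation}
where $\mu$ is the invariant probability measure and $|v|^2_\alpha=-i\alpha(v,\bar v)$. Unless stated otherwise, we fix a closed embedding $X\subset B\times\PP^k$, and take $\alpha$ to be the Fubini--Study form and $\eta$ its class.

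\begin{Lemma}\label{l:interior}
\begin{enumerate}
\item For $u\in\cO(B)$, the function $\|du\|$ is bounded on the intersection of $U$ with any compact subset of $B$.
\item If $c\colon\{|z|<1\}\to B$ is holomorphic and $c(z)\in U$ for $z\ne0$, then $\|c'(z)\|^2$ is integrable near $z=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $|v_u|_\alpha$ is continuous on $X$, so (1) follows from \eqref{e:average} and the properness of $h$.

For (2), let $\widetilde X\to X$ be a resolution that is an isomorphism over $X^{\reg}$. Let $T$ be the closure, in the product of the disc with $\widetilde X$, of the family of fibres over the punctured disc. It is an analytic variety of dimension $n+1$, proper over the disc. The form $\omega\wedge\bar\omega\wedge\alpha^{n-1}$ is smooth on $\widetilde X$, so its integral over the part of $T$ where $|z|\le1/2$ is finite. Its integral along the fibres is a nonzero constant multiple of $\|c'(z)\|^2\,dz\wedge d\bar z$.
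\end{proof}

\subsection{Meromorphic Hitchin systems}

Let $G$ be a connected reductive group, $\Sigma$ a compact Riemann surface and $D$ an effective divisor on $\Sigma$. Let $\cM$ be the reduced moduli space of semistable pairs $(P,\phi)$ of a fixed topological type, where $P$ is a $G$-bundle and $\phi\in H^0(\Sigma,\operatorname{ad}P\otimes K_\Sigma(D))$. We use three standard properties.
\begin{itemize}
\item[(P1)] The Hitchin map $H=(u_1,\dots,u_k)\colon\cM\to\C^k$ is projective \cite{Nit,Fal,Schmitt}.
\item[(P2)] Rescaling $\phi$ gives a $\C^*$-action for which each $u_i$ has a weight $d_i>0$.
\item[(P3)] There is a Poisson bracket of weight $-1$ on $\cM$ \cite{BR,Bot,Mar}.
\end{itemize}
The bracket is induced by a morphism of deformation complexes that is defined at every Higgs bundle, so it is defined at the strictly semistable points too. Its symplectic leaves are obtained by fixing the orbit of the polar part of $\phi$. In general they are not preserved by $\C^*$.

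Suppose that a finite group $\Pi$ acts on $\cM$, preserving the bracket and commuting with $\C^*$. The reduced fixed locus $\cM^\Pi$ then also satisfies (P1)--(P3). Its bracket is computed by extending functions to $\Pi$-invariant ones. This is well defined because the Hamiltonian vector field of an invariant function is tangent to $\cM^\Pi$.

\begin{Definition}\label{d:hitchin}
A \emph{meromorphic Hitchin system} is an integrable system $X\to B$ that admits a proper, generically finite Poisson morphism $j\colon X\to\cM^\Pi$ for some $G,\Sigma,D,\Pi$. Here generically finite means generically finite onto its image.
\end{Definition}

\begin{Remark}
This is the form in which Dolbeault moduli spaces arise. One passes to a Galois cover of the curve that clears the denominators of the parabolic weights and of the exponents in the irregular classes. Then $\Pi$ is the Galois group and $j$ is the pullback map, after multiplying $\omega$ by a constant. Letting $\Pi$ act on $G$ as well gives twisted groups. That $X$ is a symplectic variety with a Lagrangian fibration is part of the definition, and we do not reprove it for any particular moduli problem.
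\end{Remark}

\begin{Proposition}\label{p:hitchin}
A meromorphic Hitchin system has polynomial growth.
\end{Proposition}

\begin{proof}
Embed $\cM^\Pi$ as a closed subset of $\C^k\times\PP^l$ using (P1), and let $\alpha$ be the Fubini--Study form. On a general fibre of $h$, the class $j^*[\alpha]$ is nef and big. The fibre is an abelian variety, so this class is ample. We use it as the polarisation.

Let $w_i$ be the Hamiltonian vector field of $u_i$ on $\cM^\Pi$. On the compact set where all $|u_i|\le 1$ we have $|w_i|_\alpha\le C$. The functions $u_i\circ j$ come from $B$, and we still denote them by $u_i$. Put
\[\rho=\max\bigl(1,|u_1|^{1/d_1},\dots,|u_k|^{1/d_k}\bigr).\]
Let $b\in U$, and let $j_b$ be the composite of $j$ with the action of $\rho(b)^{-1}\in\C^*$. It maps $h^{-1}(b)$ into the compact set above. By (P2) and (P3), it maps $v_{u_i}$ to $\rho(b)^{d_i-1}w_i$. Since $\C^*$ is connected, $j_b^*\alpha$ represents the polarisation. Formula \eqref{e:average} therefore gives
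\[\|du_i\|\le C\rho^{d_i-1}.\]
It follows that $\rho$ is a Lipschitz function on $U$, so it grows at most linearly in the distance.

The map $B\to\C^k$ is proper because $H\circ j$ is proper. It is also affine, hence finite. So every function in $\cO(B)$ is integral over $\C[u_1,\dots,u_k]$, and is bounded by a constant times a power of~$\rho$.
\end{proof}

\section{The polar divisor of the periods}\label{s:polar}

From now on $h\colon X\to B$ is any integrable system of dimension $2n$ and of polynomial growth.

\subsection{Compactification and limit Hodge structures}

Let $\widetilde U\to U$ be the connected Galois cover defined by the kernel of the monodromy of $\Lambda/3\Lambda$, and let $\Gamma$ be its group. The order of $\Gamma$ divides
\[q=|\GL_{2n}(\Z/3)|.\]
Choose a normal projective compactification $\overline B$ of $B$ whose boundary is the support of an effective ample Cartier divisor. Choose a smooth projective $\Gamma$-equivariant compactification $Y$ of $\widetilde U$, with a morphism $Y\to\overline B$, such that $Z=Y\smallsetminus\widetilde U=\bigcup Z_i$ is a simple normal crossing divisor. Let $Z_\infty\subset Z$ be the preimage of $\overline B\smallsetminus B$. We call the other components of $Z$ \emph{interior}.

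The local monodromies around $Z$ are quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. On $Y$, we write $\cV$ for Deligne's canonical extension \cite{Del1} and $E\subset\cV$ for the extended Hodge subbundle. Let $N_i$ be the residue of $\nabla$ along $Z_i$. For $y\in Y$ put $I(y)=\{i\mid y\in Z_i\}$. For a set of indices $I$, put $Z_I=\bigcap_{i\in I}Z_i$ and $Z_I^\circ=\{y\mid I(y)=I\}$. We recall the following facts about variations of Hodge structure of weight one \cite{Sch,CK,Kaw}.

\begin{itemize}
\item[(H1)] Locally $\cV$ has a frame in which $\nabla=d+\sum N_i\,dz_i/z_i$, with the $N_i$ constant and $N_iN_j=0$. On $Z_I$ we thus have subbundles
\[W_0^I=\sum_{i\in I}\operatorname{im}N_i\ \subset\ W_1^I=\bigcap_{i\in I}\ker N_i,\]
preserved by $\nabla_\xi$ for all logarithmic vector fields $\xi$. The quotients $\gr_1^I=W^I_1/W^I_0$ and $\gr_2^I=\cV/W^I_1$ are the canonical extensions of flat bundles on $Z_I^\circ$.
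\item[(H2)] At every point $y$ we have $E_y\cap W_0^{I(y)}=0$.
\item[(H3)] On $Z_I^\circ$, the bundle $\gr_1^I$ is a polarised variation of Hodge structure with Hodge bundle $E\cap W_1^I$. The local system $\gr_2^I$ has a lattice and a flat positive definite form.
\item[(H4)] The Hodge norm of a nonvanishing local section of a canonical extension lies between a negative and a positive power of $\sum|\log|z_i||$. For a nonvanishing section $e$ of $E$ near a general point of $Z_i$, we have $C^{-1}\le\|e\|^2\le C|\log|z_i||$.
\item[(H5)] The vector bundle $E$ on $Y$ is nef.
\end{itemize}
By (H3) the monodromy of $\gr^I_2$ is finite. It is also trivial modulo $3$, so it is trivial. Thus $\gr_2^I$ is a trivial flat bundle on each component of $Z_I$.

\subsection{The divisor $L$}

On $\widetilde U$, let $\cW=\cV\oplus\cO s$, with the connection that extends $\nabla$ and satisfies $\nabla s=\Phi$. It is flat because $\Phi$ is closed. In a suitable flat frame the coordinates of $s$ are the constant $1$ and local primitives of the components of $\Phi$. These primitives are the \emph{periods}. They are defined only up to constants, and $\cW$ records this ambiguity.

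The connection $\cW$ is an extension of $\cO$ by $\cV$. So it is regular, with unipotent local monodromies. We denote its canonical extension by $\cW$ as well. There is an exact sequence
\[0\to\cV\to\cW\to\cO_Y\to0,\]
and $s$ is a rational section of $\cW$ mapping to $1$. The coordinates of $s$ in local frames of $\cW$ generate a fractional ideal, which contains $\cO_Y$ and is trivial on $\widetilde U$. Canonical extensions commute with pullback in the unipotent case. After an equivariant blow-up in $Z$, we may therefore assume that this ideal is $\cO_Y(L)$ for an effective $\Gamma$-invariant divisor
\[L=\sum\ell_iZ_i.\]
Any further blow-up replaces $L$ by its pullback.

Let $t=\prod z_i^{\ell_i}$ be a local equation of $L$. Then $\sigma=ts$ is a nonvanishing section of $\cW$. For a logarithmic vector field $\xi$ we have
\begin{equation}\label{e:basic}
\nabla_\xi\sigma=\frac{\xi t}{t}\,\sigma+\Psi(\xi),\qquad\text{where }\Psi=t\Phi.
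\end{equation}
Hence $\Psi(\xi)$ is regular. It lies in $E$, since $E$ is a subbundle of $\cW$. So $\Phi$ extends to a map
\begin{equation}\label{e:phi}
T_Y(-\log Z)\longrightarrow E\otimes\cO_Y(L).
\end{equation}
Let $R$ be the zero divisor of its determinant. It is effective, $\Gamma$-invariant and supported on $Z$. Writing $M$ for a divisor of $\det E$, we get
\begin{equation}\label{e:canonical}
K_Y+Z-R+M+nL\sim0.
\end{equation}

\begin{Lemma}\label{l:euler}
Let $y\in Z_1$, where $\ell_1>0$. Then $\sigma(y)\in\cV_y$, and $e=(N_1/\ell_1-1)\sigma(y)$ is a nonzero vector of $E_y$. Moreover, at $y$,
\[\Psi(z_i\partial_{z_i})=\ell_i\,e\qquad\text{for all }i\in I(y).\]
\end{Lemma}

\begin{proof}
The image of $\sigma$ in $\cO_Y$ is $t$, which vanishes at $y$. So $\sigma(y)\in\cV_y$. By \eqref{e:basic}, at $y$ we have $\Psi(z_i\partial_{z_i})=(N_i-\ell_i)\sigma$. For $i=1$ this shows that $e\in E_y$. Also $e\neq0$, because $N_1$ is nilpotent. Finally,
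\[\Psi(z_i\partial_{z_i})-\ell_ie=N_i\sigma-(\ell_i/\ell_1)N_1\sigma\]
lies in $E_y\cap W_0^{I(y)}$, which is zero by (H2).
\end{proof}

\begin{Lemma}\label{l:support}
The support of $L$ is $Z_\infty$, and $L$ is big. Every interior component of $Z$ lies in the support of $R$.
\end{Lemma}

\begin{proof}
Consider a small disc transverse to $Z_i$ at a general point $y$, with coordinate $z=z_i$.

Suppose that $Z_i$ is interior. If $\Psi(z\partial_z)$ were nonzero at $y$, then (H4) would give $\|\partial_z\|\ge C^{-1}|z|^{-1}$ on the disc. This contradicts Lemma~\ref{l:interior}(2). So $\Psi(z\partial_z)$ vanishes at $y$. Hence $Z_i$ lies in the support of $R$, and $\ell_i=0$ by Lemma~\ref{l:euler}.

Suppose that $Z_i\subset Z_\infty$ and $\ell_i=0$. By (H4), $\|z\partial_z\|\le C|\log|z||^{1/2}$. So along a radius the distance is $O(|\log|z||^{3/2})$. But some $u\in\cO(B)$ has a pole along $Z_i$, because $B$ is affine. This contradicts polynomial growth.

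A multiple of $L$ therefore dominates the pullback of an ample divisor on $\overline B$, and $L$ is big.
\end{proof}

\subsection{Positivity along the boundary}

Let $S\subset Z_\infty$ be a closed subvariety, and let $I=\{i\mid S\subset Z_i\}$. We number the components so that $1\in I$ and $\ell_1>0$. There are two cases.

We call $S$ \emph{mixed} if $\sigma|_S$ does not lie in $W_1^I$. Since $\gr_2^I$ is a trivial flat bundle, there is then a flat linear form $\gamma$ on it such that $f=\gamma(\sigma)$ does not vanish identically on $S$. These local functions define a nonzero section of $\cO_S(L)$.

We call $S$ \emph{pure} if $\sigma|_S$ lies in $W_1^I$. Then $\sigma=-e$ lies in $E$ along $S$. By (H2), its image $\hat\sigma$ in $\gr_1^I$ vanishes nowhere on $S$. On the smooth part of $S\cap Z_I^\circ$, the Hodge norm of $\hat\sigma$ defines a metric on $\cO_S(-L)$. The dual metric on $\cO_S(L)$ has curvature
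\[\theta=i\partial\bar\partial\log\|\hat\sigma\|^2.\]
By \eqref{e:basic}, for every tangent vector $\tau$ of $S$ the derivative $\nabla_\tau\hat\sigma$ also lies in the Hodge bundle of $\gr_1^I$. On that bundle, the Hodge metric is the restriction of a flat Hermitian form. Therefore
\begin{equation}\label{e:curv}
|\tau|^2_\theta=\frac{\|\nabla_\tau\hat\sigma\|^2\|\hat\sigma\|^2-|\langle\nabla_\tau\hat\sigma,\hat\sigma\rangle|^2}{\|\hat\sigma\|^4}\ \ge0,
\end{equation}
with equality when $\nabla_\tau\hat\sigma$ is proportional to $\hat\sigma$.

\begin{Proposition}\label{p:nef}
The divisor $L$ is nef.
\end{Proposition}

\begin{proof}
Since $L$ is effective, it suffices to consider a curve $S\subset Z_\infty$. If $S$ is mixed, $\cO_S(L)$ has a nonzero section. If $S$ is pure, then $\log\|\hat\sigma\|$ is subharmonic on the normalisation of $S$ away from finitely many points. By (H4), near such a point it is $O(\log|\log|w||)$ in a local coordinate $w$, so it extends as a subharmonic function. In both cases $L\cdot S\ge0$.
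\end{proof}

Let $y\in Z_\infty$. The natural map $T_Y(-\log Z)_y\to T_yY$ has image $T_yZ_{I(y)}$, and its kernel is spanned by the $z_i\partial_{z_i}$ with $i\in I(y)$. We call a vector of $T_yZ_{I(y)}$ \emph{degenerate} if it has a lift $\xi$ with $\Psi(\xi)\in\C e$. By Lemma~\ref{l:euler}, every lift then has this property.

\begin{Proposition}\label{p:key}
Let $S\subset Z_\infty$ be a closed subvariety of dimension $k$ with $L^k\cdot S>0$. Then at a general point, $S$ has no nonzero degenerate tangent vector.
\end{Proposition}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. The existence of a nonzero degenerate tangent vector is a rank condition on an algebraic bundle map. So we suppose that one exists at every general point of $S$, and derive a contradiction.

\emph{The pure case.} Here $e=-\sigma$. By \eqref{e:basic} and \eqref{e:curv}, $\theta$ has a nonzero null vector at every point of a dense Zariski open subset $S_0$ of the smooth part of $S\cap Z_I^\circ$.

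The pullback of $L$ to a resolution $S'$ of $S$ is nef and big. So for some $a>0$ we can write $aL\sim P+F$ on $S'$, with $P$ very ample and $F$ effective. Increasing $a$, we may assume that $S'\smallsetminus F$ maps isomorphically onto an open subset of $S_0$. Multiplying a basis of $H^0(P)$ by the equation of $F$ gives sections of $aL$. Let $g_0,\dots,g_r$ be their local expressions in the frame dual to $\sigma^{a}$. Then
\[\psi=\log\sum_j|g_j|^2-a\log\|\hat\sigma\|^2\]
is a globally defined function on $S'\smallsetminus F$. By (H4), it tends to $-\infty$ along $F$. It therefore attains a maximum, where $i\partial\bar\partial\psi\le0$. At that point $a\theta$ dominates a Fubini--Study form, so $\theta$ is positive definite. This is a contradiction.

\emph{The mixed case.} Let $\nu\colon S^\nu\to S$ be the normalisation. The number $L^k\cdot S$ is the intersection of $L^{k-1}$ with the zero divisor of $f$ on $S^\nu$. So $f$ vanishes along a prime divisor whose image $S_1\subset S$ satisfies $L^{k-1}\cdot S_1>0$. Take a general point $p$ of that divisor, and put $y=\nu(p)$. Choose coordinates $(w,x_1,\dots,x_{k-1})$ on $S^\nu$ at $p$ in which the divisor is $w=0$. This hypersurface maps locally isomorphically to $S_1\cap Z^\circ_{I(y)}$.

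For $j\in I(y)\smallsetminus I$, the function $\nu^*z_j$ is a power of $w$ times a unit. Hence the vector fields $w\partial_w,\partial_{x_1},\dots,\partial_{x_{k-1}}$ lift to holomorphic sections $\xi_0,\xi_1,\dots,\xi_{k-1}$ of $\nu^*T_Y(-\log Z)$. By the induction hypothesis for $S_1$, the vectors
\[e,\ \Psi(\xi_1),\dots,\Psi(\xi_{k-1})\]
are linearly independent at $p$. By our assumption on $S$, they become dependent at general points when $\Psi(\xi_0)$ is added. So near $p$
\[\Psi(\xi_0)=c_0e+\sum_{a=1}^{k-1}c_a\Psi(\xi_a)\]
with holomorphic coefficients. On $w=0$, the section $\xi_0$ is a combination of the $z_j\partial_{z_j}$ with $j\in I(y)$. There $\Psi(\xi_0)\in\C e$ by Lemma~\ref{l:euler}. So $c_1,\dots,c_{k-1}$ are divisible by $w$.

Now put
\[\xi=\xi_0-\sum_{a\ge1} c_a\xi_a-\frac{c_0}{\ell_1}z_1\partial_{z_1},\qquad \delta=\partial_w-\sum_{a\ge1}\frac{c_a}{w}\partial_{x_a}.\]
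Then $\Psi(\xi)=0$, and $\xi$ is a lift of $w\delta$. By \eqref{e:basic}, $\nabla_\xi\sigma=\kappa\sigma$ for a holomorphic function $\kappa$. On $w=0$, the operator $\nabla_\xi$ is a linear combination of the residues $N_j$, hence nilpotent. So $\kappa$ is divisible by $w$. Applying the flat form $\gamma$, we obtain
\[\delta f=(\kappa/w)f.\]
This is a linear differential equation with holomorphic coefficients, along a vector field transverse to $w=0$. Since $f$ vanishes on $w=0$, it vanishes identically. This is a contradiction.
\end{proof}

We call a prime divisor $D\subset Y$ \emph{null} if $L^{n-1}\cdot D=0$.

\begin{Corollary}\label{c:iso}
If a component of $Z_\infty$ is not null, then \eqref{e:phi} is an isomorphism at its generic point. An interior component of $Z$ whose image in $\overline B$ is not a divisor is null.
\end{Corollary}

\begin{proof}
Let $Z_1\subset Z_\infty$ be non-null. By Proposition~\ref{p:key}, at a general point of $Z_1$ the kernel of $\Psi$ is contained in $\C z_1\partial_{z_1}$. By Lemma~\ref{l:euler}, it is zero.

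A component as in the second assertion is covered generically by contracted curves that do not meet $Z_\infty$. So the restriction of $L$ to it is not big.
\end{proof}

\section{The canonical compactification}\label{s:compact}

Let $\pi\colon Y\to Q=Y/\Gamma$ be the quotient. The variety $Q$ is $\Q$-factorial and klt, and $Q\to\overline B$ is birational. Let $Z_Q$ and $Z_{Q,\infty}$ be the reduced images of $Z$ and $Z_\infty$. Then $K_Y+Z=\pi^*(K_Q+Z_Q)$, so $(Q,Z_Q)$ is log canonical.

Define $\Q$-divisors on $Q$ by $L=\pi^*L_Q$ and $R=\pi^*R_Q$. Taking norms of local equations shows that $qL_Q$ is Cartier. Put $\Theta=Z_Q-R_Q$, and define $M_Q$ by
\begin{equation}\label{e:canQ}
K_Q+\Theta+M_Q+nL_Q=0.
\end{equation}
By \eqref{e:canonical}, $\pi^*M_Q\sim_\Q M$. So $M_Q$ is nef, by (H5). The word null has the same meaning on $Q$ and its resolutions as on $Y$.

\begin{Lemma}\label{l:negative}
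At the generic point of every non-null prime divisor of $Y$, the map $\iota$ gives an inclusion
\[\pi^*\Omega^1_Q(\log Z_{Q,\infty})\subset E^*\otimes\cO_Y(-L).\]
The coefficient of $\Theta$ along every non-null prime divisor of $Q$ is nonnegative.
\end{Lemma}

\begin{proof}
There is nothing to prove for divisors meeting $\widetilde U$. For components of $Z_\infty$, Corollary~\ref{c:iso} shows that the inclusion is an equality and that the coefficient is $1$.

By the same corollary, the remaining divisors $Z_i$ lie over prime divisors of $B$. Let $u_1,\dots,u_n\in\cO(B)$ be coordinates at a general point of such a divisor. The $v_{u_j}$ have bounded norm by Lemma~\ref{l:interior}(1). By (H4), they are regular sections of $E^*$ along $Z_i$. This proves the inclusion. The form $du_1\wedge\dots\wedge du_n$, as a section of $K_Y+Z$, has divisor $\pi^*Z_Q$ along $Z_i$. Since $du_j=\Phi^t(v_{u_j})$, we get
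\begin{equation}\label{e:theta}
\pi^*\Theta=\operatorname{div}(v_{u_1}\wedge\dots\wedge v_{u_n})\ge0\qquad\text{along }Z_i.
\end{equation}
This proves the second assertion.
\end{proof}

\subsection{Degrees and volume}

\begin{Definition}\label{d:degree}
The \emph{degree} of a nonzero $u\in\cO(B)$ is the least $d\ge0$ such that $\operatorname{div}(u)+dL\ge0$ on $Y$. The \emph{volume} of the system is $\vol(X)=L_Q^n$.
\end{Definition}

The degree is finite by Lemma~\ref{l:support}, and neither notion depends on $Y$. The map $Q\smallsetminus Z_{Q,\infty}\to B$ is proper and birational. So the functions of degree at most $d$ are the sections of $\lfloor dL_Q\rfloor$. Since $L_Q$ is nef and big, they form a space of dimension $(\vol(X)+o(1))d^n/n!$, and $\vol(X)>0$.

\begin{Proposition}\label{p:jets}
Let $u_1,\dots,u_r\in\cO(B)$ be linearly independent. Then $\sum\deg u_a$ is at least the smallest possible sum of the degrees of $r$ distinct monomials in $n$ variables.
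\end{Proposition}

\begin{proof}
For a torsion-free sheaf $\cG$ on $Y$, put $\deg_L\cG=c_1(\cG)\cdot L^{n-1}$. This number does not change if $\cG$ is modified along null divisors or in codimension two. So we need only consider sheaves and maps at the generic points of non-null divisors.

Since $E$ is nef, every subsheaf of $\operatorname{Sym}^iE^*$ has nonpositive degree on general complete intersection curves. As $L$ is a limit of ample classes, such a subsheaf has $\deg_L\le0$. Lemma~\ref{l:negative} then gives
\begin{equation}\label{e:slope}
\deg_L\cG\le-i\operatorname{rank}(\cG)\,L^n\qquad\text{for every }\cG\subset\pi^*\operatorname{Sym}^i\Omega^1_Q(\log Z_{Q,\infty}).
\end{equation}

Consider the differential operators on $Q$ of order at most $k$ generated by vector fields tangent to $Z_{Q,\infty}$. Let $J^k$ be the dual sheaf of logarithmic jets. It has a filtration with quotients $\operatorname{Sym}^i\Omega^1_Q(\log Z_{Q,\infty})$ for $0\le i\le k$. These operators do not increase the order of a pole along $Z_{Q,\infty}$. So the jets of the $u_a$ define a map
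\[\bigoplus_{a=1}^r\cO_Y\bigl(-\lfloor(\deg u_a)L\rfloor\bigr)\longrightarrow\pi^*J^k.\]
For large $k$ it is injective, because the Taylor series of the $u_a$ at a point of $U$ are linearly independent. Let $\cG_i$ be the quotients of the induced filtration on the source, and let $r_i$ be their ranks. By \eqref{e:slope},
\[-\sum_a(\deg u_a)\,L^n\ \le\ \sum_i\deg_L\cG_i\ \le\ -\sum_i i\,r_i\,L^n.\]
Now $\sum r_i=r$, and $r_i$ is at most the number of monomials of degree $i$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:structure}(1) and (2)]
For (1), apply Proposition~\ref{p:jets} to the functions $1$ and $u$.

For (2), apply it to a basis of the functions of degree at most $d$ that is adapted to the filtration by degree. The basis has $r\sim\vol(X)d^n/n!$ elements, and the sum of their degrees is asymptotic to $\frac{n}{n+1}dr$. The smallest sum for $r$ monomials is asymptotic to $\frac{n}{n+1}(n!\,r)^{1/n}r$. Letting $d\to\infty$ gives $\vol(X)\le1$.
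\end{proof}

\subsection{The ample model}

We use three results from birational geometry. Recall that a sub-klt pair is defined like a klt pair, except that the boundary may have negative coefficients.
\begin{itemize}
\item[(B1)] \cite[Theorem~B]{FKL}. Let $H$ be a nef and big Cartier divisor on a smooth projective $n$-fold, and $F$ an effective divisor with $H^{n-1}\cdot F=0$. Then $H^0(jH+F)=H^0(jH)$ for all $j>0$.
\item[(B2)] \cite[Theorem~2.1]{Fuj}. Let $(Q,\Theta')$ be a projective sub-klt pair, and $H$ a nef Cartier divisor with $H-(K_Q+\Theta')$ nef and big. On a log resolution $\mu\colon Q'\to Q$, write $K_{Q'}=\mu^*(K_Q+\Theta')+A$. If $H^0(j\mu^*H+\lceil A\rceil)=H^0(j\mu^*H)$ for all $j>0$, then $jH$ is base point free for all large $j$.
\item[(B3)] \cite[Theorem~1.1]{Kol}. Let $(T,\Xi)$ be a projective klt pair of dimension $n$, and $H$ a nef Cartier divisor with $H-(K_T+\Xi)$ nef and big. Then $2(n+1)(n+2)!\,H$ is base point free.
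\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:structure}(3)]
Let $\varepsilon>0$ be small and rational. By Lemma~\ref{l:support}, the support of $R_Q+\varepsilon L_Q$ is all of $Z_Q$. So $\Theta-\varepsilon L_Q\le(1-\varepsilon')Z_Q$ for some $\varepsilon'>0$. Since $Q$ is klt and $(Q,Z_Q)$ is log canonical, the pair $(Q,(1-\varepsilon')Z_Q)$ is klt.

The divisor $M_Q+L_Q$ is nef and big. So it is $\Q$-linearly equivalent to an effective divisor $F$ such that
\[\Theta'=\Theta-\varepsilon L_Q+F\]
defines a sub-klt pair. By \eqref{e:canQ},
\begin{equation}\label{e:fano}
K_Q+\Theta'\sim_\Q-(n-1+\varepsilon)L_Q.
\end{equation}
Lemma~\ref{l:negative} and its proof show that, for small $\varepsilon$, the negative part of $\Theta'$ is supported on null divisors. Exceptional divisors of a resolution are also null. So the divisor $\lceil A\rceil$ in (B2) is effective and supported on null divisors. By (B1), the hypothesis of (B2) holds for $H=qL_Q$.

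All large multiples of $qL_Q$ are therefore base point free. They define a birational morphism $g\colon Q\to B^\sharp$ onto a normal projective variety, and $qL_Q=g^*H^\sharp$ for an effective ample Cartier divisor $H^\sharp$. The complement of $H^\sharp$ is affine, with coordinate ring $\cO(Q\smallsetminus Z_{Q,\infty})=\cO(B)$. So this complement is $B$.

The divisors contracted by $g$ are exactly the null ones. Hence $\Xi=g_*\Theta'$ is effective. By \eqref{e:fano}, $K_Q+\Theta'=g^*(K_{B^\sharp}+\Xi)$. So $(B^\sharp,\Xi)$ is klt and $-(K_{B^\sharp}+\Xi)$ is ample.

By (B3), $P_0=2(n+1)(n+2)!\,H^\sharp$ is base point free. By Kawamata--Viehweg vanishing, $H^i(jP_0)=0$ for $i>0$ and $j\ge0$. Castelnuovo--Mumford regularity then shows that $(n+1)P_0$ is very ample \cite[Example~1.8.22]{Laz}. So we may take $m=2q(n+1)^2(n+2)!$.
\end{proof}

\section{Finiteness}\label{s:finite}

Put $P=mL_Q$, the pullback of the hyperplane class of $B^\sharp$. We have $1\le P^n\le m^n$.

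\subsection{The discriminant}

Let $\Delta$ be the union of those prime divisors of $B$, contained in $B\smallsetminus U$, for which either the coefficient of $\Theta$ is positive, or the residues $N_i$ along the components of $Z$ above it are nonzero.

\begin{Lemma}\label{l:disc}
We have $U=B^{\reg}\smallsetminus\Delta$.
\end{Lemma}

\begin{proof}
Let $b\in B^{\reg}\smallsetminus\Delta$. Choose $u_1,\dots,u_n\in\cO(B)$ that are coordinates on a small ball around $b$ disjoint from $\Delta$. We must show that $h$ is smooth over $b$.

We first extend the lattice $\Lambda\subset T^*U$ to the ball. Let $D\not\subset\Delta$ be a prime divisor in $B\smallsetminus U$, and let $Z_i$ lie above it. Since $N_i=0$, the variation of Hodge structure extends across a general point of $Z_i$, and $\Lambda$ extends there to a lattice in $E^*$. By \eqref{e:theta}, $E^*=\pi^*T^*B$ at that point. The inertia group of $Z_i$ acts trivially on this fibre, hence on $\Lambda$. So $\Lambda$ extends to a lattice in $T^*B$ across a general point of $D$.

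Thus $\Lambda$ is a lattice on the ball outside a subset of codimension at least two. By Hartogs' theorem, it is spanned by $2n$ holomorphic one-forms on the ball. Take a symplectic basis of $\Lambda\otimes\Q$. The wedge product of its first $n$ elements has no zero in codimension one, hence no zero at all. The period matrix is then holomorphic on the ball. Its imaginary part is positive definite on a dense open set, hence everywhere by the minimum principle. So $\Lambda$ is a lattice over the whole ball, and the metric extends to a smooth positive definite metric there.

By continuity, the family of compact tori $T^*B/\Lambda$ over the ball acts on its preimage in $X$. Let $x\in h^{-1}(b)$, and let $u$ be a nonzero linear combination of the $u_j$. Approximate $x$ by points of smooth fibres and pass to the limit in \eqref{e:average}. This shows that the average of $|v_u|^2_\alpha$ over the orbit of $x$ is positive. Since the action preserves $v_u$, we get $v_u(x)\ne0$.

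The $du_j$ therefore span an $n$-dimensional isotropic subspace of the Zariski cotangent space at $x$, and this subspace meets the kernel of the Poisson tensor trivially. So the tensor has rank at least $2n$ at $x$. The singular locus of $X$ is a Poisson subvariety of dimension less than $2n$, and on it the rank is less than $2n$. Hence $x$ is a smooth point. The $du_j$ are independent at $x$, so $h$ is smooth at $x$.
\end{proof}

By Zarhin's trick \cite{Zar}, the abelian scheme $\cA^4\times(\cA^\vee)^4$ has a principal polarisation; see also \cite{EFGMS} for the statement in families. Over $\widetilde U$ it has a level $3$ structure. It therefore defines a morphism from $\widetilde U$ to the fine moduli space $\mathcal S$ of principally polarised abelian varieties of dimension $8n$ with level $3$ structure. By \cite{Bor}, this extends to a morphism
\[\varphi\colon Y\to\mathcal S^*\]
to the Satake compactification. The Hodge line bundle $\lambda$ on $\mathcal S^*$ is ample, and $\varphi^*\lambda$ is numerically equivalent to $8M$ \cite[Chapter~V]{FC}. The space $\mathcal S^*$ depends only on $n$.

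\begin{Lemma}\label{l:degrees}
The number $M_Q\cdot P^{n-1}$ and the degree of $\Delta$ are bounded in terms of $n$.
\end{Lemma}

\begin{proof}
A general linear curve section of $B^\sharp$ is smooth, connected, and contained in the smooth locus. Its genus is nonnegative, so $-K_{B^\sharp}\cdot P^{n-1}\le(n-1)P^n+2$. By \eqref{e:canQ} and the projection formula,
\[\Theta\cdot P^{n-1}+M_Q\cdot P^{n-1}\le(n+1)m^n.\]
The second term is nonnegative. By Lemma~\ref{l:negative}, so is the contribution of each prime divisor to the first. This bounds $M_Q\cdot P^{n-1}$. A positive coefficient of $\Theta$ is at least $1/q$, since $\pi^*\Theta$ is integral. So the inequality also bounds the total degree of the components of $\Delta$ where $\Theta$ is positive.

If $N_i\ne0$, then $\varphi$ maps $Z_i$ into the boundary of $\mathcal S^*$. Choose $k$, depending only on $n$, such that this boundary is the common zero set of some sections of $\lambda^k$. One of these sections does not vanish identically on $\varphi(Y)$. Therefore
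\[\sum_{N_i\ne0}Z_i\cdot(\pi^*P)^{n-1}\le8k\,M\cdot(\pi^*P)^{n-1}.\]
Since $\deg\pi\le q$, this bounds the degree of the remaining components.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

(1) A nondegenerate projective variety of dimension $n$ and degree at most $m^n$ lies in a projective space of dimension less than $m^n+n$. So (1) follows from Theorem~\ref{t:structure} and Lemmas~\ref{l:disc} and~\ref{l:degrees}.

(2) By (1) and the existence of Chow varieties, the pairs $(B^\sharp,U)$ form a bounded collection. After stratifying the parameter space, we may assume that the varieties $U$ form differentiably locally trivial families. Their fundamental groups are finitely generated. So each has finitely many covers of degree at most $q$, and these covers can be formed in families after a further stratification and a finite \'etale base change. Thus the covers $\widetilde U$, with their $\Gamma$-actions and the normalisations $\widetilde B^\sharp$ of $B^\sharp$ in them, also form a bounded collection.

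The closure of the graph of $\varphi$ in $\widetilde B^\sharp\times\mathcal S^*$ has degree $A^n$ with respect to the ample class $P+\lambda$, where $A=\pi^*P+8M$. The classes $A$ and $\pi^*P$ are nef, and $(\pi^*P)^n\ge1$. So the Khovanskii--Teissier inequality \cite[Theorem~1.6.1]{Laz} gives
\[A^n\le\bigl(A\cdot(\pi^*P)^{n-1}\bigr)^n.\]
This is bounded by Lemma~\ref{l:degrees}. Hence the maps $\widetilde U\to\mathcal S$ form a bounded collection. The descent of the abelian scheme from $\widetilde U$ to $U$ is determined by the action of $\Gamma$ on the level structure, for which there are finitely many choices. So the abelian schemes $\cA^4\times(\cA^\vee)^4\to U$ form a bounded collection. In particular, up to diffeomorphism there are finitely many pairs
\[\bigl(U,\ \Lambda^4\oplus(\Lambda^\vee)^4\bigr).\]

Fix such a pair. By Deligne's semisimplicity theorem \cite{Del2}, the image of $\Z[\pi_1(U)]$ in the endomorphism ring of this lattice is an order in a semisimple $\Q$-algebra. The summand $\Lambda$ is a module of $\Z$-rank $2n$ over that order. By the Jordan--Zassenhaus theorem, it has finitely many possible isomorphism classes.

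Now fix $(U,\Lambda)$. Differentiably, the Liouville fibration is a torsor under $(\Lambda\otimes\mathbb R)/\Lambda$, and so is classified by an element of the finitely generated group $H^2(U,\Lambda)$. This element is torsion. Indeed, a multisection of degree $k$ gives a rational section of the $k$-th multiple of the $\cA$-torsor, and that section is regular by Weil's extension theorem. So there are finitely many possibilities, which proves (2).

(3) There are finitely many polarisation types of degree at most $d$. For each of them, repeat the argument in (2) with $\cA$ itself and the moduli space of abelian varieties of that type with level $3$ structure. This shows that the abelian schemes $\cA\to U$ form a bounded collection.

The isomorphism $\iota$ is determined by the sections $v_u$, where $u$ runs through the affine coordinates of $B\subset\C^r$. These have degree at most $m$. By Lemma~\ref{l:negative}, $v_u$ is a regular section of $E^*\otimes\cO_Y((m-1)L)$ along all non-null divisors. These are precisely the divisors of $\widetilde B^\sharp$. So $v_u$ is a global section of the corresponding reflexive sheaf on the projective variety $\widetilde B^\sharp$. After stratifying the parameter space, we can form the resolutions, the canonical extensions and these sheaves in families. Their spaces of sections then form a scheme of finite type, which proves (3).

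(4) Fix one of the finitely many pairs $(U,\Lambda)$ found in (2). Consider the real vector space of invariant alternating forms on $\Lambda$, which is defined over $\Q$. Its nondegenerate elements form an open cone with finitely many connected components. Choose an integral form in each component.

If all invariant forms have type $(1,1)$, the signature of the associated Hermitian form is constant on each component. One component contains a polarisation, so the form chosen in that component is also a polarisation. Its degree is bounded, and (3) applies. Finally, if the monodromy is absolutely irreducible, every invariant form is a multiple of the polarisation, and so has type $(1,1)$.\hfill$\square$

\section{The Painlev\'e case}\label{s:painleve}

As an illustration, we work out the case $n=1$. The list obtained is the known one \cite{Boa,CC2}.

Here $Q=B^\sharp$ is a curve of Fano type, so it is $\PP^1$, and no point is null. Equation \eqref{e:canQ} becomes
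\[\deg\Theta+\deg M_Q+\vol(X)=2.\]
Each point at infinity contributes $1$ to $\deg\Theta$, and the volume is positive. So there is only one such point, and $B=\C$.

Let $J\to\PP^1$ be the relatively minimal elliptic surface extending $\cA$. Kodaira's canonical bundle formula gives $\chi(\cO_J)=\deg M_Q+\sum_pc_p$. Here $0\le c_p<1$ depends on the type of the fibre at $p$, and $c_p>0$ exactly for the additive types. In the normalisation of \eqref{e:theta}, $c_p$ is the order of vanishing in $E^*$ of a generator of the Lie algebra of the N\'eron model. For $p\in B$, the coefficient of $\Theta$ is therefore congruent to $c_p$ modulo $\Z$. It also lies in $[0,1)$, so it equals $c_p$. We obtain
\[\chi(\cO_J)=1-\vol(X)+c_\infty.\]

Since $0<\vol(X)\le1$, there are two possibilities. If $\chi(\cO_J)=0$, then $J$ is a product and the volume is $1$. Otherwise $\chi(\cO_J)=1$. Then $J$ is a rational elliptic surface, its fibre at infinity is additive, and $\vol(X)=c_\infty$. Eleven additive types occur on rational elliptic surfaces, and they match Boalch's eleven families. In the table, $u$ is the coordinate on $B$.

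\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|c|}
\hline
Space & Fibre at infinity & $\vol(X)$ & $\deg u$\\
\hline
Painlev\'e I & $\mathrm{II}^*$ & $5/6$ & $6/5$\\
Painlev\'e II & $\mathrm{III}^*$ & $3/4$ & $4/3$\\
Painlev\'e IV & $\mathrm{IV}^*$ & $2/3$ & $3/2$\\
Painlev\'e III and its two degenerations & $\mathrm I_2^*,\ \mathrm I_3^*,\ \mathrm I_4^*$ & $1/2$ & $2$\\
Painlev\'e V & $\mathrm I_1^*$ & $1/2$ & $2$\\
Painlev\'e VI & $\mathrm I_0^*$ & $1/2$ & $2$\\
Tame, type $\widehat E_6$ & $\mathrm{IV}$ & $1/3$ & $3$\\
Tame, type $\widehat E_7$ & $\mathrm{III}$ & $1/4$ & $4$\\
Tame, type $\widehat E_8$ & $\mathrm{II}$ & $1/6$ & $6$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{Ale} V. Alekseev, \emph{Finiteness of logarithmic Hitchin systems of fixed dimension}, arXiv:2612.31252.

\bibitem{AM} P. Argyres, M. Martone, \emph{Construction and classification of Coulomb branch geometries}, arXiv:2003.04954.

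\bibitem{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).

\bibitem{BB} O. Biquard, P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).

\bibitem{BR} I. Biswas, S. Ramanan, \emph{An infinitesimal study of the moduli of Hitchin pairs}, J. London Math. Soc. 49 (1994).

\bibitem{Boa} P. Boalch, \emph{Wild character varieties, meromorphic Hitchin systems and Dynkin diagrams}, arXiv:1703.10376.

\bibitem{Bor} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem{Bot} F. Bottacin, \emph{Symplectic geometry on moduli spaces of stable pairs}, Ann. Sci. \'Ecole Norm. Sup. 28 (1995).

\bibitem{Cao1} S. Cao, \emph{Periods, isomonodromy, and modularity of ALG/ALG$^*$ gravitational instantons}, arXiv:2611.25623.

\bibitem{Cao2} S. Cao, \emph{Asymptotics of Hitchin metrics and modularity of exceptional ALG gravitational instantons}, arXiv:2611.25655.

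\bibitem{CC1} M. Caorsi, S. Cecotti, \emph{Geometric classification of 4d $\mathcal N=2$ SCFTs}, arXiv:1801.04542.

\bibitem{CC2} M. Caorsi, S. Cecotti, \emph{Special arithmetic of flavor}, arXiv:1803.00531.

\bibitem{CK} E. Cattani, A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).

\bibitem{Cec} S. Cecotti, \emph{Direct and inverse problems in special geometry}, arXiv:2312.02536.

\bibitem{Del1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{Del2} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Dou} J. Dou\c{c}ot, \emph{Basic representations of genus zero nonabelian Hodge spaces}, SIGMA 22 (2026), 027, arXiv:2409.12864.

\bibitem{EFGMS} P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, \emph{Boundedness of some fibered $K$-trivial varieties}, arXiv:2507.00973.

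\bibitem{Fal} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Fre} D. Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. 203 (1999).

\bibitem{Fuj} O. Fujino, \emph{Basepoint-free theorems: saturation, b-divisors, and canonical bundle formula}, Algebra Number Theory 6 (2012), arXiv:math/0508554.

\bibitem{FKL} M. Fulger, J. Koll\'ar, B. Lehmann, \emph{Volume and Hilbert function of $\mathbb R$-divisors}, Michigan Math. J. 65 (2016), arXiv:1503.02324.

\bibitem{GMSY} J. Gauntlett, D. Martelli, J. Sparks, S.-T. Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. 273 (2007).

\bibitem{HO} K. Hiroe, T. Oshima, \emph{A classification of roots of symmetric Kac--Moody root systems and its application}, in Symmetries, Integrable Systems and Representations, Springer, 2013.

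\bibitem{Kaw} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. 43 (1981).

\bibitem{Kol} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Mar} E. Markman, \emph{Spectral curves and integrable systems}, Compositio Math. 93 (1994).

\bibitem{Nit} N. Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).

\bibitem{Rai} E. Rains, \emph{Generalized Hitchin systems on rational surfaces}, arXiv:1307.4033.

\bibitem{RC} Z. Ran, H. Clemens, \emph{A new method in Fano geometry}, Int. Math. Res. Not. (2000), no.~10.

\bibitem{Saw} J. Sawon, \emph{A finiteness theorem for Lagrangian fibrations}, J. Algebraic Geom. 25 (2016).

\bibitem{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

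\bibitem{Schmitt} A. Schmitt, \emph{Geometric invariant theory and decorated principal bundles}, European Mathematical Society, 2008.

\bibitem{Zar} Yu. Zarhin, \emph{A finiteness theorem for unpolarized Abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).

\end{thebibliography}

\end{document}
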